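# The moduli space $\overline{\mathcal M}_{17}$ is not uniruled

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maps from canonical curves of genus $17$ to the spinor variety $OG(7,14)$. They give a family of log Calabi–Yau fourfolds whose relative log canonical class is twice the canonical class of the moduli space. We deduce that $\overline{\mathcal M}_{17}$ has non-negative Kodaira dimension, so $17$ is the first genus in which the moduli space of curves is not uniruled. It follows that $\overline{\mathcal M}_{17,n}$ is of general type for all $n\geq1$.

## 1. Introduction

In low genus a general canonical curve lies on a fixed variety: a quadric surface in genus $4$, the quintic del Pezzo surface in genus $6$, and the spinor variety $OG(5,10)$ in genus $7$ [Muk]. Fedorchuk [Fe] and Müller [Mül] used the first two descriptions to find the last non-trivial log canonical model $\overline{\mathcal M}_g(\alpha)$. In genus $6$ the log minimal model program collapses at $\alpha=16/47$, which corresponds to the slope $47/6$.

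A collapse at a positive value of $\alpha$ occurs as long as the slope exceeds $13/2$. This is the case for $g\leq16$, where $\overline{\mathcal M}_g$ is uniruled; the last cases are [Ve], [BV] and [FV]. On the other side, $\overline{\mathcal M}_g$ is of general type for $g\geq22$ by [HM], [EH1] and [FJP]. Farkas [Fa] has recently proved the same for $g=19,20$, and has given a virtual computation for $g=21$. The genera $17$ and $18$ were left open.

The purpose of this article is to prove that
$$\kappa(\overline{\mathcal M}_{17})\geq0 .$$
Thus the first genus without such a collapse is exactly $17$.

We again map the curve to a fixed variety, namely $X=OG(7,14)\subset\mathbb P^{63}$. The maps $C\to X$ that pull $\mathcal O(1)$ back to $\omega_C$, taken modulo $\mathrm{Spin}_{14}$, form a space of expected dimension $2g-30$. For $g=17$ its expected canonical class is trivial. In families this class equals
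$$26\lambda-4\delta=2K_{\overline{\mathcal M}_{17}},$$
so the result should follow from the positivity of Hodge bundles. The closest earlier argument is Farkas' treatment of genus $20$ in [Fa], which uses positivity for a family of rank two Brill–Noether loci.

The difficulty is that no Petri theorem is available to control the singularities of our fourfolds. We replace it by a computation at a single point. In Section 2 we set up the moduli problem and compute its canonical class. In Section 3 we determine its local structure over a bielliptic curve of genus $10$ with seven nodes. Section 4 shows that the resulting volume form has no zeros in codimension $1$. In Section 5 a Frobenius splitting argument, in the spirit of [MR], shows that the general fiber is log canonical. The main results are Theorem 5.3 and Corollary 5.4.

## 2. Maps to the spinor variety

We work over $\mathbb C$. Let $V=\mathbb C^{14}$ and $W=\bigwedge^{\rm ev}\mathbb C^7$ be the vector and half-spin representations. Let $G=\mathbb G_m\times\mathrm{Spin}(V)$, of dimension $92$, with $\mathbb G_m$ acting on $W$ by scalars. Stabilizers are always taken modulo the finite kernel of the action on $W$.

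The nonzero pure spinors form a $G$-orbit $\widehat X$ of dimension $22$. Each $\alpha\in\widehat X$ has an associated maximal isotropic subspace $\Lambda_\alpha\subset V$ and a tangent space $T_\alpha\subset W$. For example, $T_1=\bigwedge^0\oplus\bigwedge^2$. The equivariant skew map $\gamma:\bigwedge^2W\to V$ pairs $\bigwedge^i$ with $\bigwedge^j$ only if $i+j\in\{6,8\}$. Hence
$$\gamma(T_\alpha,T_\alpha)=0.\tag{1}$$

We say that $\alpha,\alpha'$ are *at distance two* if $\dim\Lambda_\alpha\cap\Lambda_{\alpha'}=3$. Such a pair is conjugate to $(1,e_{1234})$. It lies in a canonical subspace $W_8=\bigwedge^{\rm ev}\mathbb C^4$, in which the pure spinors are cut out by a nondegenerate quadric $q$. Moreover $T_\alpha\cap T_{\alpha'}=\langle\alpha,\alpha'\rangle^\perp\subset W_8$.

Let $S\subset\overline{\mathcal M}_{17}$ be the locus of irreducible curves without automorphisms. It is a smooth variety of dimension $48$, with Hodge bundle $\mathbb E$ and $K_S=13\lambda-2\delta_0$. For $\phi\in W\otimes H^0(\omega_C)$, let $\langle\phi\rangle\subset W$ be the span of its values. Semistability refers to the action of $\mathrm{Spin}(V)$.

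**Lemma 2.1.** *If $\phi$ is semistable, then $\mathfrak g\cdot\langle\phi\rangle=W$.*

*Proof.* Use the grading $\mathfrak e_8=\bigoplus_{i=-2}^2\mathfrak e_i$ with $\mathfrak e_0=\mathfrak g$, $\mathfrak e_1=W$, and grading element $z$. If the claim fails, some $0\neq w\in\mathfrak e_{-1}=W^\vee$ commutes with $\langle\phi\rangle$. Complete it to an $\mathfrak{sl}_2$-triple $(w,h,w')$ with $h\in\mathfrak e_0$ and $w'\in\mathfrak e_1$.

For the Killing form we have $(h,z)=-(w,w')=-\frac12(h,h)<0$. So $h=h'-cz$ with $c>0$ and $h'\in\mathfrak{so}(V)$ rational semisimple. The centralizer of $w$ has non-negative $h$-weights. Therefore $\langle\phi\rangle$ has positive $h'$-weights, and $\phi$ is unstable. ∎

Let $\mathscr H$ be the stack of triples $(C,\mathcal P,\phi)$, where $[C]\in S$, $\mathcal P$ is a $G$-bundle of degree $0$, and $0\neq\phi\in H^0(W_{\mathcal P}\otimes\omega_C)$. Requiring $\mathcal P$ to be trivial and $\phi$ to be semistable defines the locally closed substack
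$$\mathscr H_0=[(W\otimes\mathbb E)^{ss}/G].$$
At its points, the obstruction space of $\mathscr H$ is the cokernel of
$$\mathfrak g\otimes H^1(\mathcal O_C)\xrightarrow{\ \phi\ }W\otimes H^1(\omega_C),\tag{2}$$
which vanishes by Lemma 2.1. We replace $\mathscr H$ by a smooth open neighbourhood of $\mathscr H_0$ of finite type, which is a quotient stack. The normal bundle $\mathcal N$ of $\mathscr H_0$ is the kernel of (2), and has rank $92\cdot17-64=1500$.

Let $\mathscr Z^\circ\subset\mathscr H$ be the locus where $\phi$ takes values in $\widehat X$ everywhere, and let $\mathscr Z$ be its closure. This is a version of Drinfeld's compactification [BG].

**Lemma 2.2.** *The stack $\mathscr Z^\circ$ is smooth over $S$ of relative dimension $1504$. Its complement in $\mathscr Z$ has codimension at least $2$.*

*Proof.* A point of $\mathscr Z^\circ$ is a reduction of $\mathcal P\otimes\omega_C$ to the $70$-dimensional stabilizer of a pure spinor. Bundles on a curve are unobstructed. The adjoint bundle of the reduction is the kernel of $\mathfrak g_{\mathcal P}\to\widehat T$, where $\widehat T$ is an extension of $\bigwedge^2\Lambda^\vee$ by $\mathcal O$. Since $\det\Lambda^\vee=\mathcal O_X(2)$, we have $\deg\widehat T=12\cdot32$. The relative dimension is therefore $70\cdot16+384=1504$.

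Now suppose that $\phi$ vanishes at $i$ nodes and $j$ smooth points, with total order $k\geq2i+j$ on the normalization. It defines a reduction on the partial normalization at those nodes. Adding the gluing data of $\mathcal P$ and the positions of the zeros, such triples have relative dimension at most
$$1504+22i-12k+j\leq1504-2i-11j.\qquad∎$$

**Proposition 2.3.** *There is a class $\eta\in\operatorname{Pic}(\mathscr H)_{\mathbb Q}$ which restricts to $K_{\mathscr Z^\circ/S}$ and satisfies*
$$\eta|_{\mathscr H_0}+c_1(\mathcal N)=26\lambda-4\delta_0=2K_S .$$

*Proof.* Write $d(\cdot)=c_1(R\pi_*\,\cdot\,)$, where $\pi$ is the universal curve. Then $K_{\mathscr Z^\circ/S}=d(\mathfrak g_{\mathcal P})-d(\widehat T)$.

Let $\mathcal L$ be $\omega_\pi$ twisted by the line bundle coming from the factor $\mathbb G_m$, and put $h=c_1(\mathcal L)$. On $\mathscr Z^\circ$ we have $c_1(\Lambda^\vee)=2h$ and $\operatorname{ch}_2(V_{\mathcal P})=2\operatorname{ch}_2(\Lambda^\vee)$. Hence
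$$\operatorname{ch}(\widehat T)=22+12h+\left(\tfrac52\operatorname{ch}_2(V_{\mathcal P})+2h^2\right)+\cdots.$$
By Grothendieck–Riemann–Roch we may take
$$\eta=d(\mathfrak g_{\mathcal P})-\tfrac52d(V_{\mathcal P})-8d(\mathcal L)+4d(\mathcal L^{-1})+17d(\mathcal O).$$

On $\mathscr H_0$ the bundle $\mathcal P$ is pulled back from the base. Write $h=c_1(\omega_\pi)+\pi^*\epsilon$. Then
$$\begin{aligned}\eta&=92\lambda-35\lambda-8(\lambda+16\epsilon)+4(13\lambda-\delta_0+48\epsilon)+17\lambda\\&=118\lambda-4\delta_0+64\epsilon .\end{aligned}$$
By (2) we have $c_1(\mathcal N)=-92\lambda-64\epsilon$, and the claim follows. ∎

Our test point will vanish at all nodes of the curve, so we need the following local description.

**Lemma 2.4.** *Let $(C,\phi)\in\mathscr H_0$ take values in $\widehat X$ on the smooth locus of $C$. Suppose that at each node $zw=0$ we have $\phi=(z\alpha+w\alpha'+\cdots)\,dz/z$, with $\alpha,\alpha'$ at distance two. Then:*

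*(a) The point $(C,\phi)$ lies in $\mathscr Z$.*

*(b) On $\mathscr Z\cap\mathscr H_0$, the smoothing parameter $t$ of a node is a unit times $\tilde q(c)$. Here $c\in W$ is the constant term of $\phi$ on $zw=t$, and $\tilde q$ is a quadric containing $\widehat X$ and extending $q$.*

*(c) Let $\dot\phi$ be a tangent vector to $\mathscr Z\cap\mathscr H_0$ that keeps $C$ fixed. Then $\dot\phi$ takes values in $T_\phi$, and its residue at a node lies in $T_\alpha\cap T_{\alpha'}$. Moreover,*
$$F(x,x')=\gamma(\dot\phi(x),\phi(x'))+\gamma(\phi(x),\dot\phi(x'))$$
*tends to $0$ as $x,x'$ approach the two preimages of the node at comparable rates.*

*Proof.* (a) After changing the local trivialization of $\mathcal P$, we have $\phi=(z\alpha+w\alpha')\,dz/z$. Choose $c_0\in\langle\alpha,\alpha'\rangle^\perp$ with $q(c_0)=-2q(\alpha,\alpha')$. On $zw=s^2$ the spinor $z\alpha+w\alpha'+sc_0$ is pure, and it is nowhere zero for $s\ne0$. Away from the nodes, $(\mathcal P,\phi)$ is a torsor under a smooth group on an affine curve. So these local smoothings glue to a formal deformation of the triple, which algebraizes.

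(b) The constant term of the identity $\tilde q(\phi)=0$ has the form $\tilde q(c)+2t\,\tilde q(\alpha,\alpha')+t^2(\cdots)=0$, and $q(\alpha,\alpha')\neq0$.

(c) The first two assertions follow by linearizing the purity condition. By (1), the local section $\gamma(\phi,d\phi)$ of $V\otimes\Omega^1_\pi\otimes\omega_\pi^2$ vanishes on the smooth curves of $\mathscr Z^\circ$. Since $\Omega^1_\pi$ is flat over the base, it vanishes on all of $\mathscr Z$.

At a node, its coefficient along the torsion differential $z\,dw$ is $2\gamma(\alpha,\alpha')$. Hence $\gamma(\dot\alpha,\alpha')+\gamma(\alpha,\dot\alpha')=0$. Up to sign this is the limit of $F$, because by (1) the polar parts of $\dot\phi$ contribute only $O(w^2/z)+O(z^2/w)$. ∎

## 3. A test curve

Let $E$ be an elliptic curve with transcendental $j$-invariant and invariant differential $dx$. Take general line bundles $L,M$ of degrees $5,4$. Put $A=H^0(L)^\vee$ and $N=H^0(M)^\vee$, and let $a:E\to\mathbb PA$ and $n:E\to\mathbb PN$ be the two embeddings. Let $Q$ be a general quadric containing $a(E)$. It is smooth.

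The section $Q(a(x),a(x'))$ of $L\boxtimes L$ vanishes doubly on the diagonal. Let $\widetilde\Gamma\subset E\times E$ be the residual curve, and let $\varpi:\widetilde\Gamma\to\Gamma\subset\operatorname{Sym}^2E$ be its quotient. Thus $\Gamma$ parameterizes the secant lines of $a(E)$ contained in $Q$.

On the ruled surface $\operatorname{Sym}^2E\to\operatorname{Pic}^2E$, the class of $\Gamma$ is a minimal section plus two fibers. As $Q$ varies, $\Gamma$ runs through a complete very ample linear system. So $\Gamma\cong\operatorname{Pic}^2E$, the ramification divisor $\Sigma$ of $\varpi$ consists of $10$ points, and $\widetilde\Gamma$ is smooth of genus $6$. Both projections $\mathrm{pr}_i:\widetilde\Gamma\to E$ have degree $3$.

Choose a general divisor $D=\xi_1+\dots+\xi_7$ on $\Gamma$. Denote its preimages by $P_j=(x_j,x_j')$ for $j=1,\dots,14$. Let $C_0\to E$ be the double cover on which $y^2$ equals a general section of $(LM)^2$. It has genus $10$, and $\omega_{C_0}$ is the pullback of $LM$.

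Choose a point of $C_0$ over each $x_j$. The values $y_j$ of $y$ at these points are general, since $\deg(LM)^2=18>14$. For each $k$, glue the two points belonging to $\xi_k$. This gives a curve $C$ of arithmetic genus $17$ with $[C]\in S$.

Write $\mathrm{Spin}(A,Q)=\mathrm{Sp}(U)$, with $A$ acting on $U=\mathbb C^4$ by Clifford multiplication, and let $J=\mathbb C^2$. By triality,
$$V=(U\otimes J)\perp\textstyle\bigwedge^2N,\qquad W=(A\otimes N)\oplus(U\otimes N^\vee\otimes J)\oplus(N\otimes S^2J).$$
The spinor $a\otimes n$ is pure when $Q(a)=0$, and its tangent space is
$$T_{a\otimes n}=(a^\perp\otimes n+a\otimes N)\oplus(\ker a\otimes n^\perp\otimes J)\oplus(n\otimes S^2J).\tag{3}$$
Up to nonzero constants,
$$\gamma(a\otimes n,a'\otimes n')=Q(a,a')\,n\wedge n',\qquad\gamma(a\otimes n,u\otimes\ell\otimes j)=\ell(n)\,au\otimes j .$$

Our test point is
$$\phi=a\otimes n\,\frac{dx}{y}\in W\otimes H^0(\omega_C).$$
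It satisfies the local hypotheses of Lemma 2.4. At each node,
$$T_\alpha\cap T_{\alpha'}=\langle a'\otimes n,\ a\otimes n'\rangle\oplus(\mathcal W_k\otimes J),\tag{4}$$
where $\mathcal W_k=(\ker a\cap\ker a')\otimes\langle n,n'\rangle^\perp$ has dimension $2$.

**Lemma 3.1.** *The $\mathrm{Spin}(V)$-orbit of $\phi$ is closed, so $\phi$ is semistable. Its stabilizer in $G$ is $SL(J)$.*

*Proof.* Suppose that $\phi$ has a limit under a one-parameter subgroup. The vectors $\gamma(\phi(x),\phi(x'))$ span $\bigwedge^2N$, so this subspace has non-negative weights. It is nondegenerate, so after conjugating within the associated parabolic we may assume that the subgroup lies in $\mathrm{Spin}(U\otimes J)$. The same argument, applied to $A$ inside the half-spin representation $A\perp S^2J$, moves it into $SL(J)$. This group fixes $\phi$, so the limit lies in the orbit.

An element fixing $\phi$ preserves $\bigwedge^2N$ and all the points $a(x)$ and $n(x)$. It therefore acts trivially on $A\otimes N$, and lies in $SL(J)$. ∎

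We now determine the tangent vectors $\dot\phi$ of Lemma 2.4(c), one $SL(J)$-isotypic component at a time. Write
$$\dot\phi=(\rho/y+\beta)\,dx,$$
where $\rho$ and $\beta$ are meromorphic sections of $T_\phi\otimes LM$ and $T_\phi$ on $E$. They have at most simple poles, at the points $x_j$. Since $\dot\phi$ is regular at the conjugates of the glued points,
$$\operatorname{Res}_{x_j}\rho=y_j\operatorname{Res}_{x_j}\beta.\tag{5}$$

In the $S^2J$-component there are no poles, by (4). So $\beta=0$ and $\rho\in H^0(L)\otimes S^2J$, and these vectors lie in $\mathfrak g\phi$.

**Lemma 3.2.** *There is a stable bundle $\mathcal E$ of rank $2$ and degree $7$ on $\Gamma$, with $\det\mathcal E\not\cong\mathcal O(D)$ and $\mathcal E_{\xi_k}\cong\mathcal W_k$, with the following property. If $\dot\phi$ lies in the $J$-component, its residues at the nodes are the values of an element of $H^0(\mathcal E)\otimes J$. If the residues vanish, then $\dot\phi\in\mathfrak g\phi$.*

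*Proof.* We suppress the factor $J$. The bundle $\mathcal K=n^\perp=\ker(H^0(M)\otimes\mathcal O\to M)$ is stable of rank $3$ and degree $-4$.

The bundle $\mathcal S=U/\ker a$ has rank $2$ and degree $5$, and it is also stable. Otherwise it would have a quotient line bundle of degree at most $2$, and two independent elements of $U$ would have zero wedge product. This is impossible, because the kernel of $\bigwedge^2U\to H^0(L)$ is spanned by a nondegenerate form.

Regard $\xi_k$ as a line bundle of degree $2$. Choose a basis $\theta_0,\theta_1$ of its sections, with $\theta_0$ vanishing at the two glued points. An element of $\mathcal W_k$ has the form $u\otimes\theta_0\sigma$. Here $\sigma\in H^0(M\xi_k^{-1})$, and $u/\theta_0$ spans $\operatorname{Hom}(\xi_k,\mathcal S)$. The expression
$$u\otimes\left(\tfrac{\theta_1}{\theta_0}\cdot(\theta_0\sigma)-(\theta_1\sigma)\right)$$
is a meromorphic section of $U\otimes\mathcal K$ whose two residues are opposite nonzero multiples of $u\otimes\theta_0\sigma$. Since $H^0(\mathcal K)=0$, the section $\beta$ is a sum of seven such expressions.

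The image of this expression in $\mathcal S\otimes\mathcal K$ is $u/\theta_0$ times the Koszul relation $\theta_1\otimes\theta_0\sigma-\theta_0\otimes\theta_1\sigma$. These relations fill out the two-dimensional space $H^0(\xi_k\otimes\mathcal K)$. By (3), $\beta$ maps to zero in $\mathcal S\otimes\mathcal K$. So its residues lie in the kernel of the composition map
$$\bigoplus_k\operatorname{Hom}(\xi_k,\mathcal S)\otimes\operatorname{Hom}(\mathcal K^\vee,\xi_k)\longrightarrow\operatorname{Hom}(\mathcal K^\vee,\mathcal S).\tag{6}$$

Apply the Fourier–Mukai equivalence that sends each $\xi\in\operatorname{Pic}^2E=\Gamma$ to its skyscraper sheaf. It takes $\mathcal K^\vee$ to a stable bundle $\mathcal A$ of rank $2$, and $\mathcal S$ to a shifted line bundle $\mathcal B[1]$. Put $\mathcal W=\mathcal A^\vee\otimes\mathcal B$. The target of (6) has dimension $7$, so $\deg\mathcal W=-7$. The map (6) becomes the coboundary $\mathcal W(D)|_D\to H^1(\mathcal W)$, whose kernel is $H^0(\mathcal W(D))$. We take $\mathcal E=\mathcal W(D)$. Since $\mathcal W$ does not depend on $D$, the condition on the determinant holds for general $D$.

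Now suppose the residues vanish. Then $\beta=0$, and $\rho$ lies in $H^0(\mathcal S\otimes\mathcal K\otimes M)$, which has dimension $31$. Up to a unit, $F$ equals
$$F_\rho=a(x')\langle\rho(x),n(x')\rangle-a(x)\langle\rho(x'),n(x)\rangle .$$
The two terms lie in $\ker a(x')$ and $\ker a(x)$, which are complementary for general $x,x'$. So $\rho\mapsto F_\rho$ is injective.

Each term vanishes doubly on the diagonal. If $F_\rho$ also vanishes on $\widetilde\Gamma$, it is therefore $Q(a(x),a(x'))$ times an element of $U\otimes\bigwedge^2H^0(M)$. This space has dimension $24$, and it is exhausted by the action of $U\otimes\bigwedge^2N\subset\mathfrak g$. Hence the quotient by $\mathfrak g\phi$, of dimension $7$, embeds into the sections on $\widetilde\Gamma$. Lemma 2.4(c) says that $F_\rho$ vanishes at seven general points of $\widetilde\Gamma$, so $\dot\phi\in\mathfrak g\phi$. ∎

**Lemma 3.3.** *If $\dot\phi$ is $SL(J)$-invariant, then $\dot\phi\in\mathfrak g\phi$.*

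*Proof.* Put $\mathcal T=a^\perp/a$, an orthogonal bundle of rank $3$ on $E$. The first summand of (3) maps onto $\mathcal T\otimes M^{-1}$ with kernel $a\otimes N$. Let $\bar\rho,\bar\beta$ be the images of $\rho,\beta$.

For a section $v$ of a twist of $\mathcal T$, define $g(v)=Q(v(x),a(x'))$ on $\widetilde\Gamma$. It vanishes along $\Sigma$. By (4), the residues of $\bar\rho$ and $\bar\beta$ at $x_j$ are multiples of $a(x_j')$. So $g(\bar\rho)$ and $g(\bar\beta)$ are regular at $P_j$, and Lemma 2.4(c) reads
$$\sum_{\varpi(P_j)=\xi_k}\big(g(\bar\rho)+y_j\,g(\bar\beta)\big)(P_j)=0\qquad(k=1,\dots,7).\tag{7}$$

We first describe $\bar\beta$. The three secants through a general point give three distinct isotropic lines in the fiber of $\mathcal T$, and these span it. Thus
$$g:\mathcal T\to\mathrm{pr}_{1*}\big(\mathrm{pr}_2^*L(-\Sigma)\big)$$
is injective. Both sides have rank $3$ and degree $0$, so it is an isomorphism. Its dual, the trace map $\mu\mapsto\beta_\mu:=\operatorname{Tr}(\mu\cdot a(x'))$, is then an isomorphism
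$$\mathrm{pr}_{1*}\big(\omega_{\widetilde\Gamma}(\Sigma)\otimes\mathrm{pr}_2^*L^{-1}\big)\to\mathcal T\otimes\omega_E.$$

With its natural involution, the bundle $\omega_{\widetilde\Gamma}(\Sigma+\varpi^*D)\otimes(L\boxtimes L)^{-1}$ descends to a line bundle $\mathcal G$ on $\Gamma$, of degree $10+7-15=2$. Write $LM^{-1}=\mathcal O(o)$, with section $\theta$, and put $Z=\mathrm{pr}_1^*o$. By the description of its poles, $\bar\beta\,dx$ is the trace of a section of $\varpi^*\mathcal G(Z)$.

The quotient $\varpi_*\mathcal O(Z)/\mathcal O_\Gamma$ is a line bundle of degree $3-5=-2$. Its product with $\mathcal G$ has no sections, because $D$ is general. It follows that
$$\bar\beta\,dx=\theta\beta_\mu\quad\text{for some }\mu\in H^0(\mathcal G).$$

Next we show that $\mu=0$. For $\nu\in H^0(\mathcal G)$, consider the meromorphic differential $Q(\bar\rho,\beta_\nu)$ on $E$. Near $x_j$, split the trace $\beta_\nu$ into the term from the branch through $P_j$ and the two regular terms. The first contributes $\operatorname{Res}_{P_j}\nu\,g(\bar\rho)$ to the residue. By (5), the other two contribute $y_j\operatorname{Res}_{P_j}\theta\mu\,g(\beta_\nu)$. The residue theorem and (7) now give
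$$\sum_{j=1}^{14}y_j\operatorname{Res}_{P_j}\theta\big(\mu\,g(\beta_\nu)-\nu\,g(\beta_\mu)\big)=0\quad\text{for all }\nu.$$

The left side is a skew form on the two-dimensional space $H^0(\mathcal G)$. As the $y_j$ are general, it is nondegenerate as soon as its first summand is nonzero. For this we need $g(\beta_\nu)(P_1)\neq0$, where $\nu$ spans $H^0(\mathcal G(-\xi_1))$.

This value is a sum of two terms, one for each of the other two points over $x_1$. Each term is a nonzero multiple of the value of $\nu$ at that point, since distinct isotropic lines in $\mathcal T$ are not orthogonal. By varying $\xi_2,\dots,\xi_7$ we can place the unique zero of $\nu$ anywhere on $\Gamma$. In particular we can make exactly one term vanish. So the sum is nonzero for general $D$, and $\mu=0$.

Thus $\bar\beta=0$. By (4) there are no poles, and so $\beta=0$. The symmetrization of $g(\bar\rho)$ descends to a section of a line bundle of degree $15$ on $\Gamma$. It vanishes at the ten branch points and, by (7), along $D$. So it is zero, and $g(\bar\rho)$ is anti-invariant.

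The anti-invariant sections of $L\boxtimes L$ on $\widetilde\Gamma$ form a space of dimension $15-5=10$, which is exhausted by $\mathfrak{so}(A)$. We may therefore assume $\bar\rho=0$. Then $\rho\in N\otimes H^0(M)=\mathfrak{gl}(N)$, and $\dot\phi\in\mathfrak g\phi$. ∎

Let $\mathbb G\subset\bigwedge^2H^0(\mathcal E)$ be the cone over the Grassmannian $Gr(2,7)$. Define linear forms on it by $\ell_k(s\wedge s')=\det(s,s')(\xi_k)$. Since $\det\mathcal E\not\cong\mathcal O(D)$, they span the image of $H^0(\det\mathcal E)^\vee$.

**Proposition 3.4.** *At $(C,\phi)$ the stack $\mathscr Z$ is smooth and transversal to $\mathscr H_0$. Let $[Y/G]$ be the component of $\mathscr Z\cap\mathscr H_0$ through this point. Let $B$ be the normalization of $Y/\!\!/G$, and let $b\in B$ be the image of $\phi$.*

*Then the general point of $Y$ is stable with trivial stabilizer, and $f:B\to S$ is projective and surjective, with general fiber of dimension $4$. Étale locally, $(B,b)\cong(\mathbb A^{41}\times\mathbb G,0)$. Suitable local coordinates $u_1,\dots,u_{48}$ on $S$ pull back to*
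$$s_1,\dots,s_{41},\ \ell_1,\dots,\ell_7\pmod{\mathfrak m_b^2},$$
*where the $s_i$ are the coordinates of $\mathbb A^{41}$.*

*Proof.* Write $\mathscr Z\cap\mathscr H_0=[Y'/G]$. By Lemmas 2.2 and 2.4(a), the dimension of $Y'$ at $\phi$ is at least
$$48+1504-1500+92=144.$$
By Lemma 2.4(b), its tangent space maps into the $41$-dimensional space of equisingular deformations of $C$. By Lemmas 3.1–3.3, the kernel has dimension at most $89+14$. Since $41+89+14=144$, all these bounds are equalities. This proves smoothness and transversality.

It also shows that the slice representation of $SL(J)$ is $\mathbb C^{41}\oplus(H^0(\mathcal E)\otimes J)$. Luna's slice theorem gives the local model and the claim on stabilizers. On $\mathcal W_k\otimes J$ the form $q$ is nondegenerate and $SL(J)$-invariant, so it is a nonzero multiple of the determinant. By Lemma 2.4(b), the $k$-th smoothing parameter therefore has leading term $\ell_k$, up to a nonzero scalar.

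The zero locus of the $\ell_k$ in $Gr(2,7)$ consists of the pencils lying in a line subbundle of $\mathcal E$. Such a subbundle has degree $2$ or $3$, and each case gives a family of dimension $3$. So the fiber of $f$ has dimension at most $4$ at $b$. Since $\dim B=52$, the projective morphism $f$ is surjective. ∎

## 4. The volume form in codimension 1

By Lemma 2.2, the identification of $\eta$ with the relative canonical class extends to the normalization of $\mathscr Z$. Proposition 2.3 and adjunction then give, locally over $S$, a rational $m$-canonical form $\Omega$ on $B$, for some $m>0$. The divisor $\Theta=-\frac1m\operatorname{div}\Omega$ is globally defined and satisfies
$$K_B+\Theta\sim_{\mathbb Q}3f^*K_S.\tag{8}$$
Near $b$ we have $\Theta=0$, because $SL(J)$ acts freely in codimension $1$ on the slice.

To show that $\Theta$ is effective we must control the strictly semistable points. Let $S'\subset S$ be an open subset containing only curves of the following two kinds:

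- smooth curves with no $g^1_8$, $g^3_{15}$ or $g^4_{17}$;
- one-nodal curves whose normalization has no $g^1_8$, $g^3_{14}$ or $g^4_{16}$, and no $g^3_{15}$ identifying the preimages of the node.

We can choose $S'$ with complement of codimension at least $2$. For smooth curves, the three series have Brill–Noether number $-3$, and loci with Brill–Noether number at most $-2$ have codimension at least $2$ by [EH2]. For nodal curves, use the Brill–Noether theorem in genus $16$, where there are only finitely many $g^3_{15}$.

**Lemma 4.1.** *Let $\psi\in Y$ lie over $S'$ and have closed orbit and nontrivial stabilizer $R$. Then $R=SL_2$, and $\psi$ maps to $\mathbb P^1\times OG(5,10)\subset\mathbb P(W^R)$, with degree at least $9$ on the first factor.*

*Proof.* Call a decomposition $V=V'\perp V''$ a *splitting* if every $\Lambda_{\psi(x)}$ decomposes accordingly. Both dimensions are then even. A splitting of type $(2,12)$ would put $\psi$ in a nonzero weight space of $SO_2$, contradicting semistability.

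A splitting of type $(8,6)$ gives a map from the normalization of the curve to $Q^6\times\mathbb P^3$, of total degree at most $32$. By semistability, the second component spans $\mathbb P^3$, and the span of the first is not isotropic. Project the first component from the radical of its span. We obtain a nondegenerate curve on a smooth quadric of positive dimension.

If this quadric is a conic or a surface, the degree is at least $2\cdot9$. Otherwise it is at least $17$. The second component has degree at least $15$, so both bounds are attained. Then $\psi$ has no zeros, and the $g^3_{15}$ is defined on the curve itself. This is excluded on $S'$.

A nontrivial semisimple element of $R$ gives a splitting into sums of eigenspaces, unless it has just two isotropic eigenspaces of dimension $7$. In that case $\psi$ has nonzero weight under the center of $GL_7$, which is impossible. So there is a splitting of type $(4,10)$. Then $\psi$ maps to $\mathbb P^1\times OG(5,10)$, and one factor $SL_2$ of $\mathrm{Spin}_4$ fixes $\psi$. The map to $\mathbb P^1$ is nonconstant by semistability, so its degree is at least $9$.

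Finally, take a semisimple element of $R$ that centralizes a maximal torus of this $SL_2$. It acts on the $10$-dimensional summand by a scalar, since anything else leads to a case excluded above. It fixes $\mathbb P^1$ pointwise, so it lies in $SL_2$. Hence the reductive group $R$ has rank one and equals $SL_2$. ∎

**Proposition 4.2.** *The divisor $\Theta$ is effective over $S'$.*

*Proof.* Call a rational pluricanonical form on a normal variety *zero-free* if it has no zeros in codimension $1$. We use two operations that preserve this property.

(i) *Residues.* Let $Z_1$ be a component of the common zero locus of some regular functions. Suppose that at its generic point the ambient variety is smooth, the form is a generator, and the functions have independent differentials. Then the residue is zero-free on the normalization of $Z_1$. This follows by imposing the equations one at a time, since the different of an effective boundary is effective [K2, §4.1].

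(ii) *Quotients.* Suppose a reductive group preserves the form and acts generically freely. Suppose also that the non-stable locus has codimension at least $2$ in the quotient. Then contraction with the Lie algebra gives a zero-free form on the quotient. Indeed, at stable points the slice theorem reduces this to the Hurwitz formula.

Let $\psi\in Y$ be a point over $S'$ with closed orbit and stabilizer $R$. By the étale slice theorem for stacks [AHR], $\mathscr H$ has an étale chart $[H/R]$ at $\psi$, with $H$ smooth and affine. By Luna's fundamental lemma, it induces an étale chart of $B$. After shrinking, $\mathscr H_0$ is cut out by an equivariant map $v_0:H\to\mathcal N_\psi$, and the normalization of the preimage $Z\subset H$ of $\mathscr Z$ carries an invariant zero-free form. If $R$ is trivial, we conclude by (i).

Suppose that $R=SL_2$. The non-stable locus might be a divisor in $B$, so we first let the equations vary. Choose a finite-dimensional space $\mathcal V\ni v_0$ of equivariant maps $H\to\mathcal N_\psi$ that generates all such maps over the invariants. Consider a local branch of $Y$, and the component of
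$$\{(z,v)\in Z\times\mathcal V:v(z)=0\}$$
that contains it. Let $\widetilde B$ be the quotient by $R$ of the normalization of this component. It has dimension $52+\dim\mathcal V$. We claim that its non-stable locus has codimension at least $2$.

Let $z$ have closed orbit and infinite stabilizer $R'$. The irreducible constituents of $\mathfrak g$ and $W$ under $R$ have dimension at most $3$, so the normalizer of a maximal torus has the same invariants as $R$. After shrinking, $R'$ is therefore either $R$ or a maximal torus.

The point $z$ is a triple with structure group $G'=Z_G(R')$ and values in $W^{R'}=\mathbb C^2\otimes\mathbb C^{16}$. In this subspace $\widehat X$ cuts out the $12$-dimensional cone over $\mathbb P^1\times OG(5,10)$, whose factors have indices $2$ and $8$. Let $e$ be the degree on the first factor. It can only drop under specialization, so $e\geq9$ near $\psi$. Counting as in Lemma 2.2, such triples have relative dimension at most
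$$16(\dim G'-12)+2e+8(32-e-k)+12i+j\ \leq\ 16\dim G'+64-6e.$$

The equation $v(z)=0$ imposes $\dim\mathcal N_\psi^{R'}=17\dim G'-32$ independent conditions on $v$. Passing from the stack to its chart adds $\dim Z_R(R')=\dim G'-49$. So the non-stable locus of $\widetilde B$ has dimension at most
$$48+\dim\mathcal V+47-6e\leq41+\dim\mathcal V,$$
which proves the claim.

By (i) and (ii), we obtain a zero-free form on $\widetilde B$. The chosen branch of $B$ is the normalization of a component of the fiber of $\widetilde B\to\mathcal V$ over $v_0$, and this map is smooth at its generic point. The residue along this component is $\Omega$, up to a unit. A second application of (i) finishes the proof. ∎

## 5. The Kodaira dimension of $\overline{\mathcal M}_{17}$

The canonical sheaf of $\mathbb G$ has a generator $\Omega_0$, homogeneous of degree $7$ in the Plücker coordinates $[ij]$. In characteristic $p$, the Cartier operator defines a map
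$$\Phi_0(h)=\operatorname{Car}(h\Omega_0)/\Omega_0$$
on the coordinate ring. It takes degree $d$ to degree $(d+7)/p-7$.

**Lemma 5.1.** *Let $\mathcal E$ be a stable bundle of rank $2$ and degree $7$ on an elliptic curve whose $j$-invariant is transcendental over $\mathbb F_p$. Let $\ell_1,\dots,\ell_7$ be the linear forms on $\mathbb G$ given by a basis of $H^0(\det\mathcal E)^\vee$. Then the scalar $\Phi_0\big((\ell_1\cdots\ell_7)^{p-1}\big)$ is nonzero.*

*Proof.* For degree reasons, $\Phi_0$ kills every monomial of degree $7(p-1)$ in the $\ell_k$ that has an exponent at least $p$. So the condition does not depend on the basis. It is also open in families. On a given elliptic curve, all stable bundles of this rank and degree are translates of one another. It therefore suffices to check the condition on one degeneration.

Take a cycle of seven lines, with the following bundle. Its fiber at the $i$-th node has basis $e_i,e_{i+1}$. On the line joining the nodes $i-1$ and $i$ it is $\mathcal Oe_i\oplus\mathcal O(1)$, where $\mathcal O(1)$ has sections $e_{i-1},e_{i+1}$. Then $H^1=0$, the $e_i$ form a basis of $H^0$, and the seven linear forms are $[12],[23],\dots,[71]$. This pair deforms to a general elliptic curve with a stable bundle.

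The form $\Omega_0/([12][23]\cdots[71])$ is the logarithmic form familiar from positroid varieties (see [KLS]). Indeed,
$$\Omega_0=[12]^{-4}\,d[12]\wedge\bigwedge_{j\geq3}d[1j]\wedge d[2j].$$
For $j=4,\dots,7$, replace the coordinate $[2j]$ by $[j-1,j]$, using
$$[12][j-1,j]=[1,j-1][2j]-[1j][2,j-1].$$
This turns $\Omega_0/([12]\cdots[71])$ into $\pm\bigwedge d\log$ of eleven coordinates. Such a form is fixed by the Cartier operator, so the scalar equals $1$. ∎

**Proposition 5.2.** *The pair $(B,\Theta)$ is log canonical over the generic point of $S$.*

*Proof.* Replace $S$ by a neighbourhood of $[C]$ on which $K_S$ is trivial and the coordinates $u_i$ are regular. Spread out all the data, including the local model at $b$ and a log resolution, over a finitely generated ring. Reduce to a geometric generic point of characteristic $p\gg0$, with $p\equiv1\pmod m$. The $j$-invariant remains transcendental and $\mathcal E$ remains stable.

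By duality for Frobenius, the rational section $\Omega^{(1-p)/m}$ of $\omega_B^{1-p}$ defines a $p^{-1}$-linear map $\Phi$ on the function field. The divisor of this section is $(p-1)\Theta$. So $\Phi$ preserves regular functions near $b$ and, by Proposition 4.2, over $S'$. Put
$$h=\Phi\big((u_1\cdots u_{48})^{p-1}\big).$$

Near $b$, the form $\Omega$ is a unit times $(ds_1\wedge\dots\wedge ds_{41}\wedge\Omega_0)^m$. Give the $s_i$ degree $1$. For this homogeneous form, terms of degree greater than $48(p-1)$ are sent into $\mathfrak m_b$. By Proposition 3.4, the value $h(b)$ is therefore a nonzero multiple of the scalar in Lemma 5.1. In particular $h\neq0$.

On the other hand, $h$ is regular on $f^{-1}(S')$, which is proper over $S'$. So $h$ is algebraic over the function field of $S$, and it is a unit over a dense open subset of $S$. There $\Phi$ is surjective, which means that $(B,\Theta)$ is $F$-pure. An $F$-pure pair is log canonical [HW, Theorem 3.3]. The discrepancies on the chosen resolution are the same in characteristic $0$, and the claim follows. ∎

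**Theorem 5.3.** *The moduli space $\overline{\mathcal M}_{17}$ has non-negative Kodaira dimension. In particular, it is not uniruled, and its slope is at most $13/2$.*

*Proof.* Let $B\to\widetilde S\xrightarrow{\tau}S$ be the Stein factorization of $f$. By (8) and Propositions 4.2 and 5.2, the map $(B,\Theta)\to\widetilde S$ is an lc-trivial fibration. The canonical bundle formula reads
$$3\tau^*K_S\sim_{\mathbb Q}K_{\widetilde S}+\Theta_{\widetilde S}+M_{\widetilde S}.$$
The coefficient of the discriminant $\Theta_{\widetilde S}$ along a prime divisor is one minus the log canonical threshold of its pullback. This is non-negative over $S'$, because $\Theta$ is effective there.

The moduli part $M_{\widetilde S}$ is $\mathbb Q$-linearly equivalent to an effective divisor. Indeed, it depends only on the generic fiber. By [HX, Theorem 1.1 and Corollary 1.2], the generic fiber extends to a projective log canonical pair whose log canonical class is pulled back from a birational model of $\widetilde S$. For such a fibration the moduli b-divisor is b-nef and abundant [FG, Theorem 1.1]. That is, on a suitable model it is the pullback of a nef and big $\mathbb Q$-divisor.

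The ramification divisor $K_{\widetilde S}-\tau^*K_S$ is effective as well. Pushing forward by $\tau$, we find that $K_S$ is $\mathbb Q$-effective on $S'$.

The complement of $S'$ in $\overline{\mathcal M}_{17}$ has no divisorial components other than $\Delta_1,\dots,\Delta_8$. Taking the closure and removing $\Delta_0$, we obtain an effective $\mathbb Q$-divisor without boundary components, of class
$$13\lambda-\sum_{i=0}^8b_i\delta_i,\qquad b_0\geq2.$$
The standard inequality for $b_1$ and [FP, Theorem 1.1] give
$$b_1\geq12b_0-13\geq11,\qquad b_i\geq(6i+18)b_0-13(i+1)\geq23-i\quad(2\leq i\leq8).$$
Hence the canonical class $13\lambda-2\delta_0-3\delta_1-2\sum_{i\geq2}\delta_i$ of the coarse space is $\mathbb Q$-effective. Pluricanonical forms on $\overline{\mathcal M}_{17}$ extend to any resolution of singularities [HM], so $\kappa(\overline{\mathcal M}_{17})\geq0$. ∎

**Corollary 5.4.** *(a) The smallest genus for which $\overline{\mathcal M}_g$ is not uniruled is $17$.*

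*(b) The log canonical model $\overline{\mathcal M}_{17}(\alpha)$ is birational to $\overline{\mathcal M}_{17}$ for all rational $0<\alpha\leq1$, and it is non-empty for $\alpha=0$.*

*(c) The space $\overline{\mathcal M}_{17,n}$ is of general type for every $n\geq1$.*

*Proof.* Part (a) combines the theorem with the results for $g\leq16$ quoted in the introduction.

For (b), write $K+\alpha\delta=(1-\alpha)K+\alpha(13\lambda-\delta)$. The first summand is effective, and $13\lambda-\delta$ is ample.

For (c), the forgetful map to $\overline{\mathcal M}_{17}$ has fibers of general type and maximal variation. For such a fibration over a base of non-negative Kodaira dimension, [K1] bounds the Kodaira dimension of the total space from below by that of the fiber plus the variation. Here this sum is $n+48=\dim\overline{\mathcal M}_{17,n}$. ∎

**Remark 5.5.** We do not determine the exact Kodaira dimension of $\overline{\mathcal M}_{17}$. The argument also does not cover genus $18$. In genus $g$, the computation of Proposition 2.3 gives $26\lambda-4\delta_0+4(g-17)\epsilon$, and the last term disappears only for $g=17$.
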